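# The size of nonconcatenated closed equilateral random walks in 3-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** A closed equilateral random walk with $N$ steps has size of order $N^{1/2}$. We place many such walks in a box at fixed density and condition on the event that they can be pulled apart. Polymer physicists have asked since the 1980s how much this constraint compresses each walk, and have proposed both $2/5$ and $1/3$ for the new exponent.

We prove that the exponent is $1/3$. A typical walk has hydrodynamic radius of order $N^{1/3}$, and the walks segregate into disjoint territories. The estimates are uniform in the number of walks.

We also show that $2/5$ is the correct exponent when only the linking numbers are required to vanish. More generally, if every $k$ of the walks form a homotopically trivial link, the exponent is $k/(3k-1)$. Thus linking invariants of bounded order never reproduce the effect of nonconcatenation.

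## 1. Introduction.

The closed equilateral random walk is the simplest model of a ring polymer. One ring with $N$ edges is a loose coil of size about $N^{1/2}$. In a *melt*, meaning a system of many rings at fixed density, such a coil would share its space with about $N^{1/2}$ others and be linked with many of them. Real rings are often prepared unlinked, and they stay that way. What does this do to their size?

Cates and Deutsch [6] balanced the cost of compressing a ring against the number of its neighbors and predicted the size $N^{2/5}$. Other arguments [10, 14] lead to compact rings of size $N^{1/3}$, and large simulations [11] favor this value. The compact picture is now a leading explanation for chromosome territories [12]. As far as we know, no such exponent has been established rigorously in any three-dimensional model.

This paper determines the exponent for closed equilateral random walks. Nonconcatenated rings have size $N^{1/3}$ and occupy separate territories. Rings which are only required to have linking number zero have size $N^{2/5}$, up to logarithms. These are the two ends of a sequence: forbidding linking of orders up to $k=2,3,4,\ldots$ gives the exponents
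$$\frac25,\quad \frac38,\quad \frac4{11},\quad\ldots,\quad \frac{k}{3k-1},\quad\ldots\;\longrightarrow\;\frac13 .$$

We start from a feature of the action-angle coordinates of Cantarella and Shonkwiler [5]: the dihedral angles about nonintersecting diagonals of a closed walk are independent and uniform. Folding about short diagonals therefore writes the homotopy class of one ring, in the complement of the others, as a product of independent group elements. Such a product is rarely trivial when its factors fail to commute. We find the noncommutativity in small trefoils tied in the other rings, or in Milnor's link groups. A ring then cannot afford to spend long where other rings have been, and a packing argument finishes the proof.

The tools from probability and group theory are classical; what is new is their application to melts. Two limitations should be stated at once. Our rings have no thickness and may be knotted, so the only interaction is the topological one between different rings. Also, our measures of size describe the bulk of a ring, and we prove no matching upper bound for the radius of gyration.

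## 2. Melts of closed random walks.

Let $S_t$ be the *free walk* from the origin, with independent steps uniform on the unit sphere. Throughout, $N$ is even. A *ring* is this walk conditioned on $S_N=0$ and translated so that its first vertex, the *root*, is uniform in a cube $\Omega$ of side $\Lambda$. Write $\mathbb P$ for the law of $M$ independent rings $\Gamma_1,\ldots,\Gamma_M$. They almost surely form a link.

The density is $\rho=MN/\Lambda^3$. We fix $\alpha<1/2$ and $\rho_0<\infty$, and always assume
$$N^{-\alpha}\le\rho\le\rho_0 .$$
The letters $c,C$ denote positive constants which may depend on the other fixed parameters, but never on $M$, $N$ or $\rho$.

**Definition 1.** Let $\mathcal S$ be the event that the rings lie in $\Omega$ and can be enclosed in disjoint topological balls. For $2\le k\le\infty$, let $\mathcal H_k$ be the event that the rings lie in $\Omega$ and every sublink with at most $k$ components is *homotopically trivial*. This means that its components can be separated if each may pass through itself.

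Thus $\mathcal S\subset\mathcal H_\infty\subset\cdots\subset\mathcal H_3\subset\mathcal H_2$. The condition in $\mathcal H_2$ is that all linking numbers vanish, and $\mathcal H_3$ also excludes Borromean rings.

**Definition 2.** Put $w(x)=1/\max(1,|x|)$. The *hydrodynamic radius* $R_H$ of a ring with vertices $v_0,\ldots,v_{N-1}$ is given by
$$\frac1{R_H}=\frac1{N^2}\sum_{s,t}w(v_s-v_t).$$

By the Cauchy–Schwarz inequality, if $n$ balls of radius $\lambda\ge1$ cover half of the vertices, then
$$R_H\le 8n\lambda. \tag{1}$$

**Theorem 3.** *Let $L=(N/\rho)^{1/3}$. For every $\varepsilon>0$ there is a $C$ such that the following holds for all $N\ge C$ and all $M$. Conditioned on $\mathcal S$, with probability at least $1-e^{-MN/L^2}$, we can discard at most $\varepsilon M$ rings and choose a set $V_j$ of at least $(1-\varepsilon)N$ vertices on each remaining ring $\Gamma_j$ so that:*

1. *$L/C\le R_H(\Gamma_j)\le CL$;*
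2. *$V_j$ is covered by $C$ balls of radius $L$;*
3. *any two of the sets $V_j$ are at distance at least $L/C$.*

*Moreover, $-\log\mathbb P(\mathcal S)$ lies between two positive constant multiples of $MN/L^2$.*

**Theorem 4.** *Fix $2\le k<\infty$, let*
$$R_k=\left(\frac{N^k}{\rho^{k-1}\log N}\right)^{1/(3k-1)},$$
*and suppose $\Lambda\ge R_k$. For every $\varepsilon>0$ there is a $C$ such that the following holds for $N\ge C$. Conditioned on $\mathcal H_k$, with probability at least $1-e^{-MN/R_k^2}$, all but $\varepsilon M$ of the rings satisfy*
$$R_k/C\le R_H\le CR_k\log N$$
*and have $(1-\varepsilon)N$ of their vertices in $C\log N$ balls of radius $R_k$.*

*Conditioned on $\mathcal H_\infty$, for any $M$, all but $\varepsilon M$ of the rings satisfy $L/C\le R_H\le LN^\varepsilon$, with probability at least $1-e^{-MN/L^2}$.*

In the proofs, $\lambda$ denotes the relevant scale, $L$ or $R_k$, and
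$$F=N/\lambda^2,\qquad d=k-1 .$$
The assumption on $\rho$ gives $N^c\le F\le CN^{1/3}$, so powers of $N$ are negligible beside $e^{cF}$. The scale $R_k$ is the solution of
$$F=(\rho\lambda^3/N)^d\log N. \tag{2}$$

### 2.1. Estimates for a single walk.

We use five standard facts. Let $\Phi_t$ be the density of $S_t$.

- **(W1)** By the local limit theorem, $\Phi_t\le Ct^{-3/2}$ for $t\ge4$. For fixed $A$ and large $t$, also $\Phi_t(x)\ge ct^{-3/2}$ when $|x|\le A\sqrt t$. Summing the upper bound, the expected time spent in any union of $n$ balls of bounded radius is at most $Cn^{2/3}$.
- **(W2)** The first $N-4$ steps of a ring have density at most $\sup\Phi_4/\Phi_N(0)\le CN^{3/2}$ with respect to those of a free walk.
- **(W3)** The Green's function satisfies $\sum_{t\ge0}\mathbb P(|S_t-x|\le2)\le Cw(x)$.
- **(W4)** For $C\le a\le\sqrt N$, a free walk stays within distance $a$ of its start for $N$ steps with probability at least $e^{-CN/a^2}$.
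- **(W5)** If $X_1,\ldots,X_K\in[0,1]$ are adapted, with conditional means at most $\varepsilon/4$, then $\mathbb P(\sum X_i\ge\varepsilon K)\le e^{-\varepsilon K/2}$.

The next three lemmas involve no topology, and are proved in the Appendix.

**Lemma 5.** *For $a\le\sqrt N$ and large $N$, a ring has $R_H\le a$ with probability at most $CN^{3/2}e^{-cN/a^2}$.*

**Lemma 6.** *For all $\varepsilon,H>0$ there is a $D$ such that, for large $N$, the following has probability at least $1-e^{-HN^{1/3}}$. All but $\varepsilon N$ vertices of a ring have at most $D$ vertices of the ring within distance $40$.*

**Lemma 7.** *Fix $A,p>0$ and let $\ell=r^2$ be large. Suppose $Z$ consists of at least $p\ell$ points within distance $Ar$ of the origin, and $\sum_{z,z'\in Z}w(z-z')\le Ar^3$. Then, with probability at least $c(A,p)>0$, the free walk is within distance $1$ of $Z$ at some even time $t\le\ell/2$.*

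## 3. Folds and random products in groups.

Given the even vertices of a ring or a free walk, the odd vertices are independent. Each is uniform on the circle obtained by folding about the diagonal $v_{2s}v_{2s+2}$. We *double* the walk by choosing a second, independent copy $v'_{2s+1}$ of every odd vertex. This gives a chain of unit *rhombi*
$$Q_s=(v_{2s},\,v'_{2s+1},\,v_{2s+2},\,v_{2s+1}).$$
Let the $\xi_s\in\{0,1\}$ be fair coin flips, and let $\Gamma_\xi$ use $v'_{2s+1}$ exactly when $\xi_s=1$. Then $\Gamma_\xi$ again has the law of a ring.

In this section we fix a link $\Gamma_1\cup\cdots\cup\Gamma_{j-1}$ and a doubled ring disjoint from it, so that only $\xi$ is random. Let $h$ be the homotopy class of the ring with $\xi=0$. Let $g_s$ be the class of $Q_s$, joined to the root along that ring. Then
$$[\Gamma_\xi]=g_0^{\xi_0}g_1^{\xi_1}\cdots g_{N/2-1}^{\xi_{N/2-1}}\,h. \tag{3}$$
In a unitary representation, the factor $g_s^{\xi_s}$ has mean $(1+g_s)/2$, an operator of norm at most $1$.

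**Lemma 8.** *For all $d\ge1$ and $\gamma>0$ there is a $\kappa<1$ with the following property. If $U_1,\ldots,U_d$ are unitary, and every unit vector is moved at least $\gamma$ by one of them, then $\|\prod_i(1+U_i)/2\|\le\kappa$.*

*Proof.* We have $\|(1+U)f/2\|^2=\|f\|^2-\|Uf-f\|^2/4$. Suppose the product takes a unit vector $f$ to a vector of norm at least $1-\tau$. Then each factor moves the vector it acts on by at most $\sqrt{2\tau}$. Hence $\|U_if-f\|\le(2d+2)\sqrt{2\tau}$ for every $i$, which bounds $\tau$ from below. $\square$

### 3.1. Free subgroups.

**Definition 9.** Two unit rhombi, joined at a vertex as $Q_s$ and $Q_{s+1}$ are, form a *snare* for a knot $\Gamma$ if each has linking number $\pm1$ with $\Gamma$, and the squares of their classes, based at the common vertex, freely generate a free subgroup of $\pi_1(\mathbb R^3\setminus\Gamma)$.

**Proposition 10.** *There is an absolute constant $\kappa<1$ with the following property. Suppose $n$ disjoint pairs $\{s,s+1\}$ give snares, each for some $\Gamma_i$ with $i<j$. Then the probability that $\Gamma_\xi$ is contractible in $\mathbb R^3\setminus\Gamma_i$ for every $i<j$ is at most $\kappa^n$.*

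*Proof.* Read (3) in $G=\prod_{i<j}\pi_1(\mathbb R^3\setminus\Gamma_i)$. The probability that $[\Gamma_\xi]=1$ is a matrix entry of $\prod_s(1+g_s)/2$ acting on $\ell^2(G)$, so it is at most the norm of this operator.

For a snare, $g_s^2$ and $g_{s+1}^2$ freely generate a free subgroup of one factor, and hence of $G$. By Kesten's theorem [13], the average of the four operators $g_s^{\pm2},g_{s+1}^{\pm2}$ has norm $\sqrt3/2$. So $g_s$ or $g_{s+1}$ moves any given unit vector by at least $(1-\sqrt3/2)/2$. Apply Lemma 8 to each of the $n$ pairs. $\square$

### 3.2. Link groups.

For the events $\mathcal H_k$ the relevant groups are nilpotent. We need the following facts.

**Theorem 11** (Milnor [16]). *Let $J$ be a homotopically trivial link with at most $d$ components. Let $G(J)$ be the quotient of $\pi_1(\mathbb R^3\setminus J)$ in which each meridian commutes with all its conjugates.*

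- *The group $G(J)$ is nilpotent of class at most $d$.*
- *Sending a chosen meridian of the $i$th component to $1+X_i$ defines a homomorphism from $G(J)$ to the units of the ring of integer polynomials in noncommuting $X_i$, modulo monomials with a repeated letter.*
- *Adding a component to $J$ gives a homotopically trivial link if and only if that component is trivial in $G(J)$.*

The *linking vector* of a loop $g$ is $a(g)=\sum_{i<j}\operatorname{lk}(g,\Gamma_i)X_i$.

**Proposition 12.** *There is a $\kappa_d<1$ with the following property. Suppose all sublinks of $\Gamma_1\cup\cdots\cup\Gamma_{j-1}$ with at most $d+1$ components are homotopically trivial. Suppose there are $X$ disjoint intervals of indices $s$, in each of which the vectors $a(g_s)$ span a space of dimension at least $n$. Then the hypothesis on sublinks still holds after adding $\Gamma_\xi$ with probability at most $\kappa_d^{\,T}$, where*
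$$T=\min\left\{\lfloor X/d\rfloor,\binom nd\right\}.$$

*Proof.* Write $[a_1,\ldots,a_d]$ for the iterated Lie bracket of linking vectors, with all monomials containing a repeated letter deleted. For $d=1$ this is just $a_1$.

We claim that if $W_1,\ldots,W_d$ are spaces of dimension at least $n$, then the brackets with $a_u\in W_u$ span at least $\binom nd$ dimensions. By row reduction, each $W_u$ contains vectors with $n$ different lowest indices. Choose the $a_u$ with distinct lowest indices $i_1,\ldots,i_d$. At least $\binom nd$ sets $\{i_1,\ldots,i_d\}$ arise in this way. Weight each monomial by the sum of its indices. The part of $[a_1,\ldots,a_d]$ of lowest weight is a nonzero multiple of $[X_{i_1},\ldots,X_{i_d}]$. These parts are independent for different index sets, which proves the claim.

Group the intervals into runs of $d$ consecutive ones. By the claim and multilinearity, we can choose one rhombus from each interval in the first $T$ runs so that the resulting $T$ brackets are linearly independent. Condition on all the other coins. Then (3) keeps its form with only the chosen factors present. Each is replaced by a conjugate, which has the same linking vector.

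Let $G=\prod_JG(J)$, where $J$ ranges over the sublinks with at most $d$ components. By Theorem 11 we must bound the probability that $[\Gamma_\xi]=1$ in $G$. Let $z_u$ be the iterated commutator of the $d$ elements in the $u$th run. It is central, and its expansion in each factor is $1$ plus the part of the $u$th bracket using only the letters of $J$. Hence $z_1,\ldots,z_T$ are a basis of a central subgroup isomorphic to $\mathbb Z^T$.

For a character $\chi$ of this subgroup, let $\pi_\chi$ be the induced unitary representation of $G$, and let $f_\chi$ be a unit vector supported on the identity coset. Then
$$\mathbf 1_{\{g=1\}}=\int\langle\pi_\chi(g)f_\chi,f_\chi\rangle\,d\chi .$$
The element $z_u$ acts as the scalar $\chi(z_u)$, and it is a word of bounded length in the elements of its run. So if $|\chi(z_u)-1|\ge1$, one of those elements moves any given unit vector by a definite amount. Lemma 8 then bounds the norm of the mean of that run by some $\kappa<1$ depending only on $d$. The numbers $\chi(z_u)$ are independent and uniform on the circle, so the probability is at most $(\frac13+\frac23\kappa)^T$. $\square$

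## 4. Small trefoils on a closed random walk.

We now show that a ring has snares nearly everywhere along its length. The exceptions must be rare enough to stay rare after conditioning.

**Definition 13.** Let $0<\delta<1$. A vertex of a knot $\Gamma$ is *$\delta$-armed* if some snare for $\Gamma$ lies within distance $4$ of the vertex and stays more than $\delta$ away from $\Gamma$.

**Lemma 14.** *For every $D$ there are $\delta,p_0>0$ such that the following holds whenever $|x-y|\le1$ and $E$ is a union of at most $D$ unit segments. Let $\gamma$ be a $14$-step walk from $x$ conditioned to end at $y$. With probability at least $p_0$, the vertex $x$ is $\delta$-armed on every polygonal knot which agrees with $\gamma\cup E$ in the ball of radius $5$ about $x$.*

*Proof.* We first build a thin equilateral trefoil, as Kim, No and Oh do [15]. The trefoil has an arc presentation with five arcs [7]. Each arc lies in its own half-plane, or *page*, and joins two of five points $b_1,\ldots,b_5$ on the common boundary line, the *binding*. Space the $b_i$ a distance $\tau$ apart and the pages an angle $\tau$ apart. Draw each arc as the unit legs of an isosceles triangle. This gives an equilateral decagon within $O(\tau)$ of a unit segment.

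Next we find a snare. Choose $m_0,\ldots,m_5$ on the binding, a distance $\tau$ apart, with $b_i$ the midpoint of $m_{i-1}m_i$. For each $i$ take two new pages, at angle at least $\tau/2$ from the old ones. One lies between the two pages used at $b_i$, and the other lies just outside them. In each, erect an isosceles triangle with unit legs on $m_{i-1}m_i$. The four legs form a rhombus $Q_i$. The knot crosses the union of the two triangles once, so $Q_i$ is a meridian, which we orient positively.

As in any arc presentation, the meridians at the binding points generate the knot group. That group is not cyclic, so for some $i$ the loops $Q_i,Q_{i+1}$, based at $m_i$, are different elements.

The trefoil group maps onto $\mathrm{PSL}_2(\mathbb Z)$ with cyclic kernel generated by an element of linking number $6$. Our two meridians therefore have different images. These are the transvections $v\mapsto v+\det(u,v)u$ for two nonparallel primitive vectors $u$. In the basis formed by those vectors, the matrices are
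$$\begin{pmatrix}1&n\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\-n&1\end{pmatrix},\qquad n\in\mathbb Z\setminus\{0\}.$$
Their squares freely generate a free group [18]. So $Q_i,Q_{i+1}$ form a snare.

Now we splice the trefoil into a walk from $x$ to $y$. Choose a point $a$ at distance $1.9$ from both. Let $I$ be the unit segment leaving $a$ directly away from their midpoint. Every two-step walk from $a$ to $x$ or $y$ lies in the cone at $a$ of half-angle $35^\circ$ opposite to $I$. Perturb $a$ and $I$ slightly so that $I$ misses $E$, and let $\beta$ be a thin convex neighborhood of $I$.

Place the decagon and the snare inside $\beta$, with the binding at the end far from $a$. Open the decagon at one apex, moving the two legs slightly apart in their page. Join the free ends to $x$ and $y$ by generic two-step walks. The new edges leave the cylinder of radius $1$ about the binding within length $O(\tau^2)$, before they can reach another page. So, for small $\tau$, this $14$-step walk meets $\beta$ in a single trefoil arc, and $Q_i,Q_{i+1}$ are the same two meridians of it. If a knot $\Gamma$ meets $\beta$ in this arc, then $\pi_1(\beta\setminus\Gamma)$ injects into $\pi_1(\mathbb R^3\setminus\Gamma)$. Hence the two rhombi are a snare for $\Gamma$.

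All of this persists, with a fixed $\delta$, under small perturbations of the walk and of $E$. The walk is not collinear, so the map taking a walk to its endpoint is a submersion there. Since $\Phi_{14}$ is bounded, a neighborhood of the walk has conditional probability bounded below for all nearby $y$. Finally, only segments meeting the closed ball of radius $5$ matter, so $(y-x,E-x)$ ranges over a compact set. A finite cover gives uniform $\delta$ and $p_0$. $\square$

Let $\theta>0$ be a small constant, to be chosen after all the others. Let $\ell$ be a multiple of $14$ nearest to $(\theta\lambda)^2$, and put
$$r=\sqrt\ell,\qquad K=\lfloor(N-4)/\ell\rfloor\sim F/\theta^2 .$$
Divide the first $K\ell$ vertices of a ring into $K$ *blocks* of $\ell$ consecutive vertices.

**Definition 15.** Given $A\ge2$ and $p,\delta>0$, a block is *good* if:

1. it lies within distance $Ar$ of its first vertex;
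2. the sum of $w(v_s-v_t)$ over pairs of its vertices is at most $Ar^3$;
3. at least $p\ell$ of its vertices are $\delta$-armed.

**Proposition 16.** *For all $\varepsilon,H>0$ there are $A,p,\delta$, independent of $\theta$, such that the following holds for every small $\theta$ and all large $N$. The probability that more than $\varepsilon K$ blocks of a ring fail to be good is at most $e^{-HF}$.*

*Proof.* Cut the ring into *windows* of $14$ steps, the last possibly shorter. Call a full window *slack* if its endpoints are within distance $1$. Choose $\sigma>0$ so that a block of a free walk contains $4\sigma\ell$ slack windows on average.

For a free block, Doob's inequality controls condition 1. The sum in condition 2 has mean at most $Cr^3$ by (W1). So for large $A$ and $\ell$, with probability at least $1-\varepsilon/8$, the block satisfies both conditions and has at least $2\sigma\ell$ slack windows. By (W2) and (W5), at most $\varepsilon K/2$ blocks of the ring fail this, except with probability $CN^{3/2}e^{-\varepsilon K/4}$.

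Call a window *crowded* if more than $D$ windows start within distance $40$ of its start. Recall that $F\le CN^{1/3}$. By Lemma 6 we can choose $D$ so that, except with probability $e^{-2HF}$, at most $\varepsilon\sigma N/4$ windows are crowded. Then at most $\varepsilon K/2$ blocks contain more than $\sigma\ell$ crowded windows.

Now condition on the endpoints of all the windows, which makes the windows independent. Consider a block with at least $\sigma\ell$ slack, uncrowded windows. We can select $\sigma\ell/D$ of them whose starts are more than $40$ apart. Only windows starting within distance $19$ of a point can meet the ball of radius $5$ about it. Lemma 14, with $14D$ segments, therefore gives an event of probability at least $p_0$ for each selected window. These events depend on disjoint sets of windows, so they are independent.

With $p=p_0\sigma/(2D)$, condition 3 fails for this block with probability at most $e^{-c\ell}$. Since $\ell\ge c\theta^2N^{2/3}$ and $K\sim F/\theta^2$, the sum of all the error terms is at most $e^{-HF}$. $\square$

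**Lemma 17.** *There is a $c_*=c_*(A,p,\delta)>0$ such that the following holds for large $N$. Let $Z$ be a set of at least $p\ell/2$ armed vertices in a good block of a ring $\Gamma$. Start a doubled free walk of $\ell$ steps within distance $3Ar$ of the first vertex of that block. With probability at least $c_*$, two consecutive rhombi of the walk form a snare for $\Gamma$ and lie within distance $5$ of a single point of $Z$.*

*Proof.* By Lemma 7, with probability bounded below, the walk comes within distance $1$ of some $z\in Z$ at an even time at most $\ell/2$. Stop at the first such time and take the snare which arms $z$.

With probability at least $c(\delta)$, eight more steps bring the walk within $\delta/4$ of the first vertex of the snare. The law of a rhombus has full support in the compact space of unit rhombi with a given first vertex. So, again with probability at least $c(\delta)$, every vertex of the next two rhombi is within $\delta$ of the corresponding vertex of the snare. The straight-line homotopy between the two pairs misses $\Gamma$. $\square$

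## 5. The cost of the constraints.

To control the conditioned melt we need a lower bound for the probability of the condition.

**Proposition 18.** *There is a $C_0$ such that, for large $N$, we have $\mathbb P(\mathcal S)\ge e^{-C_0MF}$ when $\lambda=L$, and $\mathbb P(\mathcal H_k)\ge e^{-C_0MF}$ when $\lambda=R_k\le\Lambda$.*

*Proof.* Divide $\Omega$ into $n^3$ cubical cells, where $n=\lceil\Lambda/\lambda\rceil$. Their side is between $\lambda/2$ and $\lambda$. Put $q=\lceil M/n^3\rceil\le\lceil\rho\lambda^3/N\rceil$. If $\lambda=L$ then $q=1$. If $\lambda=R_k$ then (2) gives $q^d\log N\le CF$.

In each cell take the concentric cube of half the side, and cut it into $q$ parts of equal volume. The roots fall in $M$ different parts with probability at least $8^{-M}M!/M^M\ge(8e)^{-M}$.

Add the rings one at a time. Require each to stay within $\lambda/10$ of its root, and hence inside its cell. For $\mathcal H_k$, also require it to be trivial in $G(J)$ for every set $J$ of at most $d$ earlier rings in that cell. There are at most $q^d$ such sets. By Theorem 11 these requirements imply the event in question. It remains to show that each ring meets them with conditional probability at least $e^{-CF}$.

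Loops with at most $N$ edges through a given root represent at most $N^C$ elements of each $G(J)$. Indeed, such a loop is a word of length $O(N^2)$ in the Wirtinger generators. Each generator is conjugate to one of the chosen meridians by a word of length $O(N^2)$. Substitute these expressions into themselves $d$ times and then drop the innermost conjugators, as in [17]. In a group of class $d$ this does not change the element, and it yields a word of length $N^C$ in the chosen meridians. Finally, the free nilpotent group of class $d$ on $d$ generators has polynomial growth.

Give a free walk of $N/2$ steps from the root a *label*: close it with a straight segment and record its class in every $G(J)$. The number of labels is at most $N^{Cq^d}\le e^{CF}$ for $\mathcal H_k$, and there is just one label for $\mathcal S$. Let $f_a(y)$ be the density, at the endpoint $y$, of walks which have label $a$ and stay within $\lambda/10$ of the root.

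A ring consists of two such half-walks with a common endpoint, and it is trivial in all the $G(J)$ when their labels agree. By Cauchy–Schwarz, (W1) and (W4), the required probability is at least
$$\frac1{\Phi_N(0)}\sum_a\int f_a(y)^2\,dy\;\ge\;\frac{\left(\sum_a\int f_a\right)^2}{\Phi_N(0)\,\lambda^3\,e^{CF}}\;\ge\;e^{-C'F}.\qquad\square$$

Let $\mathcal E$ be one of $\mathcal S,\mathcal H_k,\mathcal H_\infty$, taking $\lambda=L$ for the last. Call $\Gamma_j$ *admissible* if $\Gamma_1\cup\cdots\cup\Gamma_j$ satisfies the topological condition defining $\mathcal E$. Given $\varepsilon$, we fix from now on
$$H=(C_0+2)/\varepsilon .$$

**Corollary 19.** *Suppose we declare certain rings bad, by a rule for $\Gamma_j$ which depends only on $\Gamma_1,\ldots,\Gamma_j$. Suppose that, given the earlier rings, $\Gamma_j$ is both bad and admissible with probability at most $e^{-HF}$. Then, conditioned on $\mathcal E$, the probability of at least $\varepsilon M$ bad rings is at most $e^{-MF}$.*

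*Proof.* On $\mathcal E$ every ring is admissible. Summing over the possible sets of bad rings and dividing by $\mathbb P(\mathcal E)$ gives the bound $2^Me^{-\varepsilon HMF}e^{C_0MF}\le e^{-MF}$. $\square$

## 6. The size of a ring in a melt.

In both proofs we take $A,p,\delta$ from Proposition 16, applied with $2H$, and $c_*$ from Lemma 17. None of these depends on $\theta$. It is enough to obtain the conclusions with a fixed multiple of $\varepsilon$ in place of $\varepsilon$.

### 6.1. Nonconcatenated rings.

*Proof of Theorem 3.* Say that a block of $\Gamma_j$ *intrudes* if its first vertex is within $3Ar$ of the first vertex of a good block of an earlier ring. Declare $\Gamma_j$ bad if any of the following holds:

- $R_H(\Gamma_j)\le\theta L$;
- more than $\varepsilon K$ of its blocks are not good;
- more than $\varepsilon K$ of its blocks intrude.

For small $\theta$, the first two events have probability at most $e^{-2HF}$ each, by Lemma 5 and Proposition 16.

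For the third, fix the earlier rings and double $\Gamma_j$. Let $Y$ count the intruding blocks; it depends only on the even vertices. Let $X$ count the blocks in which two consecutive rhombi form a snare for an earlier ring. An admissible ring is contractible in the complement of every earlier ring, so Proposition 10 gives
$$\mathbb P(\Gamma_j\text{ admissible},\,Y>\varepsilon K)\le\mathbb E\left[\kappa^X;\,Y>\varepsilon K\right].$$
For a free walk, Lemma 17 says that each intruding block contributes to $X$ with conditional probability at least $c_*$. Conditioning block by block gives $\mathbb E[\kappa^Xe^{c_1Y}]\le1$, where $c_1=c_*(1-\kappa)$. By (W2), the displayed probability is at most $CN^{3/2}e^{-c_1\varepsilon K}$. This is below $e^{-2HF}$ for small $\theta$, so Corollary 19 applies.

For a ring which is not bad, let $V_j$ consist of the vertices of its good, nonintruding blocks. Then $|V_j|\ge(1-3\varepsilon)N$. Any two of these sets are at distance at least $3Ar-2Ar\ge r$, which proves part 3.

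Choose a maximal $r$-separated subset of each $V_j$, and let $n_j$ be its size. The union of these subsets is $r$-separated and lies in $\Omega$. Hence
$$\sum_jn_j\le C(\Lambda/r)^3\le CM/\theta^3 .$$
After discarding $\varepsilon M$ more rings we have $n_j\le C/(\varepsilon\theta^3)$. The $n_j$ balls of radius $r\le L$ about the chosen points cover $V_j$. This proves part 2, and part 1 follows from (1) and the definition of a bad ring.

Finally, Proposition 18 gives the lower bound on $\mathbb P(\mathcal S)$. We have just shown that, on at least half of $\mathcal S$, half of the rings have $R_H\le CL$. By independence and Lemma 5,
$$\tfrac12\mathbb P(\mathcal S)\le2^M\left(CN^{3/2}e^{-cF}\right)^{M/2},$$
which gives the upper bound. $\square$

### 6.2. Constraints of finite order.

Under these weaker constraints, it takes many earlier rings to keep a new ring out of a region. We keep a list of them for each region.

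*Proof of Theorem 4.* Tile space by *boxes* of side $r$. For a box $b$, let $b^*$ be the ball of radius $2Ar$ about its center. With $\eta>0$ a small constant, put
$$q=\lceil(F/\theta)^{1/d}\rceil,\qquad m=\eta\rho r^3/q .$$
A ring is *thin* at $b$ if it has at most $m$ vertices in $b^*$.

Each box carries a list of rings, initially empty. We process the rings in order, and the next two definitions refer to the lists as they stand before $\Gamma_j$. A block of $\Gamma_j$ starting in $b$ is:

- *trapped* if the list of $b$ has $q$ entries;
- *clear* if fewer than $p\ell/2$ of its vertices are within distance $6$ of a vertex in $b^*$ of a ring on that list.

Append $\Gamma_j$ to the list of $b$ if it is thin at $b$ and has a good, clear, untrapped block starting in $b$. No list ever has more than $q$ entries.

Declare $\Gamma_j$ bad if $R_H(\Gamma_j)\le\theta\lambda$, or if more than $\varepsilon K$ of its blocks are not good, or more than $\varepsilon K$ are not clear, or more than $\varepsilon K$ are trapped. The first two events are handled as before.

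*Blocks which are not clear.* The listed rings have at most $qm$ vertices in $b^*$. By (W1), a free block spends expected time at most $C(qm)^{2/3}\le C(\eta\rho_0)^{2/3}\ell$ within distance $6$ of them. Choose $\eta\le\varepsilon^2/27$ so small that the block fails to be clear with probability at most $\varepsilon/4$. By (W2) and (W5), the third event has probability at most $CN^{3/2}e^{-\varepsilon K/2}$.

*Trapped blocks.* Each ring on a full list has a good, clear block starting in the box. The $6$-neighborhood of that block lies in $b^*$. So the block has at least $p\ell/2$ armed vertices whose balls of radius $5$ miss all the rings listed before it.

Start a doubled free block in this box. By Lemma 17, for each listed ring there is probability at least $c_*$ that some rhombus has linking number $\pm1$ with it and $0$ with all its predecessors on the list. With probability at least $c_*/2$, this happens for at least $c_*q/2$ of the listed rings. The corresponding linking vectors contain a triangular matrix with nonzero diagonal, so they are independent.

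Let $Y$ count the trapped blocks of the doubled ring. Let $X$ count the blocks whose linking vectors span at least $n=\lceil c_*q/2\rceil$ dimensions. For a free walk, conditioning block by block gives $\mathbb E[e^{c_2Y-X}]\le1$ with $c_2=c_*/4$. Hence, by (W2),
$$\mathbb P\left(Y>\varepsilon K,\;X<c_2\varepsilon K/2\right)\le CN^{3/2}e^{-c_2\varepsilon K/2}.$$
If $X\ge c_2\varepsilon K/2$, then both $\lfloor X/d\rfloor$ and $\binom nd$ are at least $cF/\theta$, with $c$ independent of $\theta$. By Proposition 12, the ring is then admissible with conditional probability at most $\kappa_d^{\,cF/\theta}$. For small $\theta$ all our error terms add up to less than $e^{-HF}$, so Corollary 19 applies.

*Packing.* A ring which is not bad has at least $(1-4\varepsilon)N$ vertices in good, clear, untrapped blocks. Such a block, starting in $b$, lies in $b^*$. Either the ring is not thin at $b$, or it is on the list of $b$.

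Each list entry accounts for at most $m$ vertices, and at most $27(\Lambda/r)^3$ boxes meet $\Omega$. Over all the rings, the second alternative therefore accounts for at most
$$27(\Lambda/r)^3qm=27\eta MN\le\varepsilon^2MN$$
vertices. Discard the at most $\varepsilon M$ rings with more than $\varepsilon N$ of these.

Each remaining ring has $(1-5\varepsilon)N$ vertices in balls $b^*$ at which it is not thin. These balls have radius at most $\lambda$ for small $\theta$. A point lies in at most $CA^3$ of them, so their number is at most
$$\frac{CN}{m}\le C\,\frac{N}{\rho\lambda^3}\,F^{1/d}. \tag{4}$$
For $\mathcal H_k$ we have $\lambda=R_k$, and (2) shows that (4) is at most $C(\log N)^{1/d}$. For $\mathcal H_\infty$ we have $\lambda=L$ and may take $d$ as large as we please. Then (4) is $CF^{1/d}\le N^\varepsilon/8$. In both cases (1) gives the upper bound on $R_H$, and the lower bound holds because the ring is not bad. $\square$

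## 7. Comparison with existing work, conclusion and future directions.

Cates and Deutsch [6] charged a ring of size $R$ the confinement cost $N/R^2$, plus one unit for each of its $\rho R^3/N$ neighbors. Theorem 4 shows that this accounting is right, up to logarithms, when topology is represented by linking numbers, as in the theories of Edwards [9] and Brereton and Vilgis [4]. Constraints of order $k$ charge for each set of $k-1$ neighbors, which gives (2). Under true nonconcatenation, even one neighbor is too expensive to overlap substantially.

The rigorous work we know of on linked random polygons estimates how likely, or how complicated, the linking is; see for example [1, 3]. It does not describe the rings conditioned to be unlinked.

Several ideas used above have earlier sources. A loop among fixed obstacles has long been modeled by a walk on a free group [14], and Varopoulos [19] related Brownian motion to the knot group. Small trefoils are the basis of Diao's proof that long equilateral polygons are knotted [8]. The rate $N^{1/3}$ in Lemma 6 is familiar from the Wiener sausage [2].

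Some questions remain.

- Is the radius of gyration of a typical ring also of order $N^{1/3}$? The lower bound follows from Theorem 3 and Jensen's inequality. For the upper bound one must exclude long thin arms, and rings divided among a few distant territories.
- Does Theorem 3 hold when every ring is also unknotted, or self-avoiding? These are the cases usually simulated. Our method would need estimates for a single such ring that we do not know how to prove.
- Does $-\log\mathbb P(\mathcal S)/(MN/L^2)$ converge as $M,N\to\infty$? We expect a limit given by a partition of space into cells that minimizes the mean Dirichlet eigenvalue.
- What is the correct power of $\log N$ in Theorem 4?

## Appendix: Proofs of the estimates for a single walk

*Proof of Lemma 5.* Consider a free walk. By (W1), $\sup_x\mathbb E\,w(S_t-x)\le C(1+t)^{-1/2}$. Let $X$ be the sum of $w(S_s-S_t)$ over $s$ in one interval of $m$ times and $t$ in the next such interval. Condition on the first interval and apply the Markov property in the second. For an integer $1\le p\le m$ this gives
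$$\mathbb EX^p\le p!\sum_{u_1+\cdots+u_p\le m}\;\prod_{i=1}^p\frac{Cm}{\sqrt{1+u_i}}\le p!\left(Cme\sum_{u\ge0}\frac{e^{-pu/m}}{\sqrt{1+u}}\right)^p .$$
The last sum is at most $3\sqrt{m/p}$, so $\|X\|_p\le Cm^{3/2}\sqrt p$. This also holds for $p>m$, since $X\le m^2$.

Decompose $U=\sum_{s<t\le N}w(S_s-S_t)$ dyadically. There are $O(N/m)$ terms of this kind for each power of two $m\le N$. Hence $\|U\|_p\le CN^{3/2}\sqrt p$, and so $\mathbb P(U\ge uN^{3/2})\le Ce^{-cu^2}$.

For a ring, the diagonal and the last three vertices contribute $O(N)$ to $N^2/R_H$. So $R_H\le a$ forces the pairs $s<t\le N-4$ to contribute at least $N^2/(3a)$. Apply (W2) with $u=\sqrt N/(3a)$. $\square$

*Proof of Lemma 6.* Tile space by cubes of side $40$. Call a time *excessive* if the walk is then in a cube it has already visited at least $2b$ times. Cut the first $N-4$ steps of a free walk into stretches of length $n=\lfloor\tau N^{2/3}\rfloor$, leaving a remainder of $o(N)$ steps.

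At an excessive time, one of two things holds. The first is that the cube had $b$ visits before the current stretch began. There are at most $N/b$ such cubes, so by (W1) the stretch spends conditional expected time at most $C(N/b)^{2/3}$ in them. The second is that the cube had $b$ earlier visits within the stretch. By (W3) and Markov's inequality, this has probability at most $C/b$.

The conditional expected fraction of excessive times in a stretch is therefore at most $C/(\tau b^{2/3})+C/b$. Put $\varepsilon'=\varepsilon/100$. Choose $\tau$ small, and then $b$ so large that this fraction is at most $\varepsilon'/4$. By (W2) and (W5), a ring has at most $\varepsilon'N+o(N)$ excessive times, except with probability
$$CN^{3/2}\exp\left(-\varepsilon'N^{1/3}/(4\tau)\right)\le e^{-HN^{1/3}} .$$

Call a cube *heavy* if it contains more than $4b$ vertices. Most visits to a heavy cube are excessive, so the heavy cubes contain at most $3\varepsilon'N$ vertices. Together with their neighboring cubes, they contain at most $81\varepsilon'N$. Every other vertex has at most $D=108b$ vertices within distance $40$. $\square$

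*Proof of Lemma 7.* Let $X$ count the pairs $(t,z)$ with $t\in[\ell/4,\ell/2]$ even, $z\in Z$ and $|S_t-z|\le1$. By (W1),
$$\mathbb EX\ge c\,\ell\,|Z|\,r^{-3}\ge c'r .$$
By (W1), (W3) and the Markov property,
$$\mathbb EX^2\le C\ell r^{-3}\sum_{z,z'\in Z}w(z-z')\le C'r^2 .$$
Hence $\mathbb P(X>0)\ge(\mathbb EX)^2/\mathbb EX^2\ge c(A,p)$. $\square$

## References

[1] Arsuaga, J., Blackstone, T., Diao, Y., Karadayi, E. and Saito, M. (2007). Linking of uniform random polygons in confined spaces. *J. Phys. A* **40** 1925–1936.

[2] van den Berg, M., Bolthausen, E. and den Hollander, F. (2001). Moderate deviations for the volume of the Wiener sausage. *Ann. of Math.* **153** 355–406.

[3] Blair, R., Pongtanapaisan, P. and Soteros, C. E. (2026). Entanglement complexity of spanning pairs of lattice polygons. arXiv:2601.11481.

[4] Brereton, M. G. and Vilgis, T. A. (1995). The statistical mechanics of a melt of polymer rings. *J. Phys. A* **28** 1149–1167.

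[5] Cantarella, J. and Shonkwiler, C. (2016). The symplectic geometry of closed equilateral random walks in 3-space. *Ann. Appl. Probab.* **26** 549–596.

[6] Cates, M. E. and Deutsch, J. M. (1986). Conjectures on the statistics of ring polymers. *J. Physique* **47** 2121–2128.

[7] Cromwell, P. R. (1995). Embedding knots and links in an open book I: Basic properties. *Topology Appl.* **64** 37–58.

[8] Diao, Y. (1995). The knotting of equilateral polygons in $\mathbb R^3$. *J. Knot Theory Ramifications* **4** 189–196.

[9] Edwards, S. F. (1968). Statistical mechanics with topological constraints II. *J. Phys. A* **1** 15–28.

[10] Grosberg, A. Yu., Nechaev, S. K. and Shakhnovich, E. I. (1988). The role of topological constraints in the kinetics of collapse of macromolecules. *J. Physique* **49** 2095–2100.

[11] Halverson, J. D., Lee, W. B., Grest, G. S., Grosberg, A. Y. and Kremer, K. (2011). Molecular dynamics simulation study of nonconcatenated ring polymers in a melt. I. Statics. *J. Chem. Phys.* **134** 204904.

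[12] Halverson, J. D., Smrek, J., Kremer, K. and Grosberg, A. Y. (2014). From a melt of rings to chromosome territories: The role of topological constraints in genome folding. *Rep. Prog. Phys.* **77** 022601.

[13] Kesten, H. (1959). Symmetric random walks on groups. *Trans. Amer. Math. Soc.* **92** 336–354.

[14] Khokhlov, A. R. and Nechaev, S. K. (1985). Polymer chain in an array of obstacles. *Phys. Lett. A* **112** 156–160.

[15] Kim, H., No, S. and Oh, S. (2014). Equilateral stick number of knots. arXiv:1401.7383.

[16] Milnor, J. (1954). Link groups. *Ann. of Math.* **59** 177–195.

[17] Milnor, J. (1957). Isotopy of links. In *Algebraic Geometry and Topology* 280–306. Princeton Univ. Press.

[18] Sanov, I. N. (1947). A property of a representation of a free group. *Dokl. Akad. Nauk SSSR* **57** 657–659.

[19] Varopoulos, N. Th. (1985). Brownian motion can see a knot. *Math. Proc. Cambridge Philos. Soc.* **97** 299–309.
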